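\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
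\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\codim}{codim}

\title{On the quantization of Hitchin duality and the quasi-classical geometric Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective curve of genus at least two in characteristic zero, and let $r\ge 2$. Over the locus of integral spectral curves, the $\GL_r$ Hitchin system has a Fourier--Mukai self-duality, due to Arinkin. We prove that this duality can be quantized to all orders. It deforms to an equivalence between sheaves on the moduli stack of $\lambda$-connections and modules over $\lambda$-differential operators on the moduli stack of bundles, where $\lambda$ is a formal parameter. The equivalence takes tensor product with the universal $\lambda$-connection to the Hecke functor. With a Whittaker normalization, its kernel is unique up to a unique isomorphism.

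As a consequence, quantizations of a Poincar\'e sheaf on an integral, possibly singular, Hitchin fibre correspond bijectively to formal $\lambda$-connections, and each of them is a component of a Hecke eigensheaf.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected projective curve of genus $g\ge2$ over an algebraically closed field $k$ of characteristic zero. The geometric Langlands correspondence for $\GL_r$ relates $\cD$-modules on the stack of rank $r$ bundles on $X$ to sheaves on the stack of rank $r$ connections. Each side is the member $\lambda=1$ of a family over the affine line. One replaces differential operators by their Rees algebra, and connections by Deligne's $\lambda$-connections. At $\lambda=0$ both sides become sheaves on the moduli of Higgs bundles, and the correspondence should become the Fourier--Mukai transform along the fibres of the Hitchin map.

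Much is known at the two ends. The equivalence at $\lambda=1$ is proved in \cite{GLC}. At $\lambda=0$, Donagi and Pantev \cite{DP1} proved the duality away from the discriminant for all reductive groups. For $\GL_r$, Arinkin \cite{Ar3} extended it to the \emph{elliptic locus}, where the spectral curve is only required to be integral. Neither end, however, provides an equivalence in a family through $\lambda=0$.

In this article we construct such a family over the formal neighbourhood of $\lambda=0$, on the whole elliptic locus.

\subsection{Quasi-classical geometric Langlands correspondence}

The idea of approaching the Langlands correspondence by deformation quantization of the Fourier--Mukai transform goes back to Arinkin \cite{Ar1,Ar2}. See also Donagi--Pantev \cite{DP1,DP2} and the introduction of \cite{PT}. We first put the problem in a precise form.

Put $A_n=k[\lambda]/\lambda^n$. Let $\Bun^d$ be the stack of bundles of rank $r$ and degree $d$, rigidified by the scalar automorphisms. For a smooth stack $\cY$, let $\bD(\cY;A_n)$ be the derived category of modules over $\lambda$-differential operators modulo $\lambda^n$. Thus $\bD(\cY;k)=\QCoh(T^*\cY)$. Let
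$$j:M^d\hookrightarrow T^*\Bun^d$$
be the open subscheme of Higgs bundles with integral spectral curve.

\begin{defi}\label{def:sides}
(1) Let $\bD^{\el}(\Bun^d;A_n)\subset\bD(\Bun^d;A_n)$ be the full subcategory of objects whose reduction modulo $\lambda$ lies in $j_*\QCoh(M^d)$. This is the localization of the automorphic category to the elliptic locus.

(2) Let $\Loc_n$ be the stack over $A_n$ of bundles of rank $r$ and degree $0$ with a $\lambda$-connection whose reduction modulo $\lambda$ has integral spectral curve. Let $\cE_n$ be the universal $\lambda$-connection. Let $\QCoh(\Loc_n)_d$ be the category of complexes on which the scalar automorphisms act with weight $d$.

(3) Let $\Hk^d$ be the rigidified stack of triples $(E'\subset E,x)$, where $\deg E=d$ and $E/E'$ has length one and is supported at $x$. Let $p:\Hk^d\to\Bun^{d-1}$ and $q:\Hk^d\to\Bun^d\times X$ send such a triple to $E'$ and to $(E,x)$. The \emph{Hecke functor} is the pull-back followed by the de Rham direct image,
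$$H=q_+p^+:\bD(\Bun^{d-1};A_n)\to\bD(\Bun^d\times X;A_n).$$
\end{defi}

\begin{conj}[Quasi-classical geometric Langlands correspondence]\label{conj}
The Fourier--Mukai equivalences $\QCoh(\Loc_1)_d\cong\QCoh(M^d)$ lift, compatibly in $n$, to equivalences $\QCoh(\Loc_n)_d\cong\bD^{\el}(\Bun^d;A_n)$ which take tensor product with $\cE_n$ to the Hecke functor.
\end{conj}

For $r=1$ this is the formal version of the transform of Laumon and Rothstein \cite{La2,Ro}. Arinkin's thesis \cite{Ar1} studies the Fourier transform of quantized integrable systems. In \cite{Ar2} he describes the formal moduli of $\lambda$-connections of rank two with smooth spectral curve. The general results of Toda \cite{To1} and Arinkin--Block--Pantev \cite{ABP} transport a deformation of one side of a Fourier--Mukai equivalence to some deformation of the other side. A priori that deformation is non-commutative and twisted by a gerbe, and the difficulty is to identify it. An analogous statement in characteristic $p$ is due to Bezrukavnikov--Braverman \cite{BB}, and to Groechenig \cite{Gr} on the elliptic locus. It rests on the Azumaya property of differential operators, which is not available here. Recently Toda \cite{To2,To3} extended the equivalence at $\lambda=0$ beyond the elliptic locus.

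As far as we know, Conjecture \ref{conj} has remained open for every $r\ge2$.

\subsection{Quantization of the Fourier--Mukai transform}

Our main theorem proves the conjecture. The transform $\Phi_1^d$ below is Arinkin's, normalized with a theta characteristic as in Subsection \ref{sub:poincare}.

\begin{theo}\label{theo:main}
For all $n\ge1$ and $d\in\mathbb Z$ there is an $A_n$-linear equivalence
$$\Phi^d_n:\QCoh(\Loc_n)_d\xrightarrow{\ \sim\ }\bD^{\el}(\Bun^d;A_n)$$
with the following properties.
\begin{enumerate}[(1)]
\item $\Phi_1^d$ is the Fourier--Mukai transform, and $\Phi^d_{n+1}$ reduces to $\Phi^d_n$ modulo $\lambda^n$.
\item There are isomorphisms, functorial in $\cN$ and compatible in $n$,
$$H\big(\Phi_n^{d-1}(\cN)\big)\cong(\Phi_n^d\boxtimes\mathrm{id}_X)(\cN\otimes\cE_n).$$
\end{enumerate}
\end{theo}

Passing to the limit gives an equivalence over $\mathrm{Spf}\,k[[\lambda]]$. The theorem also describes all quantizations of the classical eigensheaves. For a Higgs bundle $G\in\Loc_1(k)$, let $\cP^d_G$ be the Fourier--Mukai transform of the skyscraper sheaf at $G$. It is a maximal Cohen--Macaulay sheaf on a Hitchin fibre.

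\begin{cor}\label{cor:eigen}
Fix $G\in\Loc_1(k)$ and $n\ge1$. To every $\lambda$-connection $E$ over $A_n$ lifting $G$ one can attach objects $\cP^d_E\in\bD(\Bun^d;A_n)$ lifting $\cP_G^d$, with isomorphisms
$$H(\cP_E^{d-1})\cong\cP_E^d\boxtimes E .$$
For each $d$, the map $E\mapsto\cP^d_E$ is a bijection from isomorphism classes of lifts of $G$ to isomorphism classes of lifts of $\cP_G^d$.
\end{cor}

\begin{rmk}
The proof does not use \cite{GLC}. The parameter $\lambda$ is formal throughout, and we do not compare our functor with the equivalence at $\lambda=1$. Compatibility with Hecke functors always refers to the functor $H$ of the standard representation.
\end{rmk}

\subsection{Lifting Hecke eigen-kernels}

Both results follow from a rigidity theorem for kernels. Fix a line bundle $\vartheta$ with $\vartheta^2\cong K_X$, and put
$$E_0=\bigoplus_{i=0}^{r-1}\vartheta^{r-1}\otimes K_X^{-i},\qquad\Gamma=\Aut(E_0)/\Gm,\qquad m=\dim\Gamma .$$
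Let $\iota:\mathrm B\Gamma\to\Bun^0$ be the residual gerbe of $E_0$. We write $\bD(\cY;\Loc_n)$ for the category of families of modules on $\cY$ parametrized by $\Loc_n$.

\begin{defi}\label{def:kernel}
A \emph{normalized eigen-kernel of level $n$} consists of
\begin{itemize}
\item objects $\cP^d\in\bD(\Bun^d;\Loc_n)$ of weight $-d$, for $d\in\mathbb Z$;
\item isomorphisms $\epsilon^d:H(\cP^{d-1})\xrightarrow{\sim}\cP^d\boxtimes\cE_n$;
\item a morphism $w:\cO[m]\to\iota^+\cP^0$ in $\bD(\mathrm B\Gamma;\Loc_n)$.
\end{itemize}
\end{defi}

The morphism $w$ plays the role of the Whittaker normalization of \cite{FGV}. In Section \ref{sec:classical} we make Arinkin's sheaf into a normalized eigen-kernel $(\cP_1^d,\epsilon_1^d,w_1)$ of level $1$.

\begin{theo}\label{theo:kernel}
For every $n$, the eigen-kernel $(\cP_1^d,\epsilon_1^d,w_1)$ lifts to a normalized eigen-kernel of level $n$. The lift is unique up to a unique isomorphism.
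\end{theo}

We lift one order at a time, \'etale locally on the moduli space. The self-extensions of the kernel form the exterior algebra of the tangent module $T$, so the obstruction to lifting is a bivector. The key point is that the Hecke functor acts on this algebra by the rule
$$v\mapsto v\otimes1+1\otimes v\qquad(v\in T).$$
This forces the bivector to vanish, and it singles out one lift of each $\cP^d$. The remaining obstruction to lifting $\epsilon^d$ is a vector field. It vanishes because Hecke modifications at distinct points commute. Finally $w$ removes all automorphisms, so the local lifts glue.

\subsection{Notations}

\noindent(1) Derived categories are taken as stable $\infty$-categories, and functors between them are derived. A functor is \emph{continuous} if it preserves colimits. We write $\Ext^*(\cF)$ for the algebra $\Ext^*(\cF,\cF)$.

\medskip
\noindent(2) We put $S=T^*X$, with projection $\pi:S\to X$. A Higgs bundle is identified with its spectral sheaf on $S$.

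\medskip
\noindent(3) A subscript $n$ indicates an object over $A_n$, or the reduction of an object modulo $\lambda^n$. The abbreviation MCM stands for maximal Cohen--Macaulay.

\section{Foundations on $\lambda$-differential operators}

\subsection{Modules and functors}\label{sub:functors}

For a smooth scheme $Y$, let $\cD^\lambda_Y$ be the Rees algebra of $\cD_Y$ for the order filtration. A left module over it is an $\cO_Y[\lambda]$-module with a flat $\lambda$-connection. For a commutative $k[\lambda]$-algebra $R$, let $\bD(Y;R)$ be the quasi-coherent derived category of $\cD_Y^\lambda\otimes_{k[\lambda]}R$. For a smooth algebraic stack $\cY$, the category $\bD(\cY;R)$ is defined by smooth descent. It is the category of $R$-modules in $\bD(\cY;k[\lambda])$. It satisfies flat descent in $R$, so $\Spec R$ may be replaced by an algebraic stack over $k[\lambda]$.

We use the standard functors; see \cite{La1,Si}. A morphism $f$ of smooth stacks has a pull-back $f^+$, which is $f^*$ on the underlying $\cO$-modules. A smooth proper representable morphism $q$ of relative dimension $e$ has a direct image
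$$q_+\cF=q_*(\Omega_q^\bullet\otimes\cF)[e],$$
formed with the relative $\lambda$-de Rham complex. The external product $\boxtimes$ is taken over $R$. These functors are continuous and linear, so they commute with extension and restriction of scalars in $R$. They are compatible with composition, base change and external products.

Suppose that $\lambda=0$ in $R$. Then
$$\bD(\cY;R)=\QCoh(T^*\cY\times\Spec R),$$
where $T^*\cY$ is the derived cotangent stack. A morphism $f:\cY\to\cY'$ gives a correspondence
$$T^*\cY\xleftarrow{\ f_1\ }\cY\times_{\cY'}T^*\cY'\xrightarrow{\ f_2\ }T^*\cY',$$
and the two functors become
\begin{equation}\label{eq:limit}
f^+=f_{1*}f_2^*,\qquad q_+=q_{2*}\big(\omega_q\otimes q_1^*(-)\big).
\end{equation}
The second formula holds because the de Rham complex becomes the Koszul complex of $q_1$.

\subsection{Infinitesimal liftings}

Let $R_{n+1}$ be a flat $A_{n+1}$-algebra, and put $R_i=R_{n+1}/\lambda^i$. A \emph{lift} of $\cF\in\bD(\cY;R_n)$ is an object $\wt\cF\in\bD(\cY;R_{n+1})$ together with an identification of its reduction with $\cF$.

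\begin{lemma}\label{lem:lift}
Assume that the reduction $\cF_1\in\bD(\cY;R_1)$ is bounded.
\begin{enumerate}[(1)]
\item There is a class $o(\cF)\in\Ext^2(\cF_1)$ which vanishes if and only if $\cF$ has a lift.
\item If $o(\cF)=0$, the isomorphism classes of lifts form a torsor under $\Ext^1(\cF_1)$. We write $[\wt\cF]-[\wt\cF']$ for the difference of two lifts.
\item Obstructions and differences are preserved by continuous $R_{n+1}$-linear functors which preserve bounded objects.
\item If $\Ext^{<0}(\cF_1)=0$ and $\End(\cF_1)=R_1$, then $\Ext^{<0}(\cF)=0$ and $\End(\cF)=R_n$. The same holds for any lift, with $R_{n+1}$ in place of $R_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The square-zero extension $R_{n+1}\to R_n$ has kernel $R_1$, so it is a fibre product $R_n\times_{R_n\oplus R_1[1]}R_n$ of derived rings. On an affine chart of $\cY$, the same holds after tensoring with $\cD^\lambda$. By \cite[Theorem 16.2.0.2]{Lu}, the categories of bounded above modules form a cartesian square. This passes to $\cY$ by descent.

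Thus a lift is an identification of the two extensions of scalars of $\cF$ to $R_n\oplus R_1[1]$ which reduces to the identity. Equivalently, it is a null-homotopy of a morphism $\cF_1\to\cF_1[2]$. This gives (1) and (2). A continuous linear functor commutes with all these changes of scalars, which gives (3). Part (4) follows by induction from the triangles $\cF_1\to\cF_{i+1}\to\cF_i$ and the five lemma.
\end{proof}

Let $R_1$ be a smooth $k$-algebra and $\cF\in\bD(\cY;R_1)$. For $v\in\Der_k(R_1)$, extension of scalars along $1+\varepsilon v:R_1\to R_1[\varepsilon]/\varepsilon^2$ gives a first order deformation of $\cF$. Its class is the \emph{Kodaira--Spencer class} $\ks_\cF(v)\in\Ext^1(\cF)$. It is $R_1$-linear in $v$ and invariant under isomorphisms. It satisfies
\begin{equation}\label{eq:ks}
\ks_{\Psi(\cF)}(v)=\Psi\big(\ks_\cF(v)\big),\qquad
\ks_{\cF\boxtimes\cF'}(v)=\ks_\cF(v)\boxtimes\mathrm{id}+\mathrm{id}\boxtimes\ks_{\cF'}(v).
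\end{equation}
Here $\Psi$ is any continuous functor defined over $k$, such as the Hecke functor.

\subsection{Higgs bundles and $\lambda$-connections}\label{sub:moduli}

Let $B\subset\bigoplus_{i=1}^rH^0(X,K_X^i)$ be the open set of integral spectral curves, and let $\Sigma\subset B\times S$ be the universal curve. The smooth curves form a dense open subset of $B$. By \cite{BNR}, Higgs bundles with spectral curve $\Sigma_b$ are torsion-free sheaves of rank one on $\Sigma_b$. They are stable. We use the following facts.
\begin{enumerate}[(a)]
\item $M^d$ is a smooth quasi-projective variety, and $\cM:=\Loc_1$ is a $\Gm$-gerbe over $M^0$. Because $\Bun^d$ is rigidified, $T^*\Bun^d$ has no derived structure along $M^d$.
\item The map $M^d\to B$ is flat and projective. Its fibres are integral local complete intersections in which the line bundles are dense \cite{AIK}.
\item The locus in $B$ where the $\delta$-invariant of $\Sigma_b$ is at least $\delta$ has codimension at least $\delta$ \cite{Ng,AF}.
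\end{enumerate}

\begin{lemma}\label{lem:loc}
The stack $\Loc_n$ is a $\Gm$-gerbe over a smooth separated $A_n$-scheme $L_n$ of finite type, and $L_1=M^0$.
\end{lemma}

\begin{proof}
This is well known; cf.\ \cite{Si}. Deformations of $(E,\nabla)$ are governed by the complex $\mathcal End\,E\to\mathcal End\,E\otimes K_X$. Since the Higgs bundle is simple, the trace-free part has no $\mathbb H^0$, and by duality no $\mathbb H^2$. So all automorphisms are scalars, and the only obstruction is the one for the determinant. Line bundles of degree zero with a $\lambda$-connection form an affine bundle over the Picard stack, so this obstruction vanishes. Hence $\Loc_n$ is smooth over $A_n$. Its rigidification $L_n$ is a nilpotent thickening of the scheme $M^0$.
\end{proof}

\begin{defi}
A \emph{chart} is an \'etale map $U=\Spec R_1\to M^0$ with a lift to $\cM$.
\end{defi}

A chart extends uniquely to \'etale maps $\Spec R_n\to L_n$. By smoothness these lift compatibly to $\Loc_n$, and we fix such lifts. For each weight, they identify families of that weight on $\Loc_n\times_{L_n}\Spec R_n$ with objects of $\bD(\cY;R_n)$.

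\section{The classical limit}\label{sec:classical}

In this section $\lambda=0$. We construct the normalized eigen-kernel of level $1$.

\subsection{The Poincar\'e sheaf}\label{sub:poincare}

Put $F_0=\pi^*\vartheta^{r-1}|_\Sigma$, so that $\pi_*F_0\cong E_0$. For a sheaf $F$ on a spectral curve, write $F^\flat=F\otimes F_0^{-1}$. Let $F\in M^d$ and $G\in\cM$ have the same spectral curve $\Sigma_b$, and assume that one of them is invertible. Put
\begin{equation}\label{eq:P}
P_{F,G}=\det R\Gamma(F^\flat\otimes G^\flat)^{-1}\otimes\det R\Gamma(F^\flat)\otimes\det R\Gamma(G^\flat)\otimes\det R\Gamma(\cO_{\Sigma_b})^{-1}.
\end{equation}
We have $\deg F^\flat=d$ and $\deg G^\flat=0$. So this line has weight $0$ in $F$ and weight $-d$ in $G$. It defines a line bundle on an open substack of $M^d\times_B\cM$.

\begin{theo}[Arinkin {\cite[Theorems A and C]{Ar3}}]\label{theo:arinkin}
This line bundle extends to an MCM sheaf $P^d$ on $M^d\times_B\cM$, which is flat over both factors with MCM fibres. The integral transform with kernel $P^d$ is an equivalence $\QCoh(\cM)_d\cong\QCoh(M^d)$.
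\end{theo}

Our $P^d$ is the dual of Arinkin's sheaf; up to a shift and a line bundle from $B$, it is the kernel of his inverse transform. The statement for families and for arbitrary $d$ is obtained by \'etale descent on $B$; see \cite{Gr} and \cite[Section 4]{MSY}.

Define a line bundle on $\Bun^d$ by
$$\Theta_E=\det R\Gamma(X,E\otimes\vartheta)^{-r}\otimes\det R\Gamma(X,\det E\otimes\vartheta).$$
Its weight is $-rd+rd=0$, so it does descend to the rigidified stack. We set
$$\cP_1^d=(j\times\mathrm{id})_*(\Theta\otimes P^d)\in\bD(\Bun^d;\cM),\qquad\Phi_1^d(\cN)=R\Gamma(\cM,\cP_1^d\otimes\cN).$$
By Theorem \ref{theo:arinkin}, the functor $\Phi_1^d$ is fully faithful with image $j_*\QCoh(M^d)$.

\subsection{The Hecke property}

The Hecke property of Arinkin's transform is known; cf.\ \cite{Gr}. We give a proof, since we need it for kernels and with the exact normalization. The first lemma is the uniqueness of intermediate extensions of coherent complexes, as in \cite{AB}.

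\begin{lemma}\label{lem:IC}
Let $Y$ be a scheme of finite type, $Y'\subset Y$ a closed subset, and $\cK_1,\cK_2$ bounded coherent complexes. Assume that for every point $y\in Y'$ there is an integer $i$ such that, for $\nu=1,2$,
$$(\cK_\nu)_y\in D^{\le i},\qquad R\Gamma_y(\cK_\nu)\in D^{\ge i+2}.$$
Then every isomorphism $\cK_1\cong\cK_2$ over $Y\setminus Y'$ extends uniquely to an isomorphism over $Y$.
\end{lemma}

\begin{proof}
Let $\mathcal H=R\mathcal Hom(\cK_\nu,\cK_\mu)$ with $\mu,\nu\in\{1,2\}$. For $y\in Y'$ we have
$$R\Gamma_y(\mathcal H)=R\Hom\big((\cK_\nu)_y,R\Gamma_y(\cK_\mu)\big)\in D^{\ge2}.$$
Hence $R\Gamma_{Y'}(Y,\mathcal H)\in D^{\ge2}$. So restriction to $Y\setminus Y'$ is bijective on all four groups $\Hom(\cK_\nu,\cK_\mu)$.
\end{proof}

Put $N=M^d\times_B\Sigma$. It is a reduced Cartier divisor in $M^d\times S$. Let $Z$ be the scheme of triples $(F'\subset F,s)$, where $F\in M^d$ and $F/F'$ has length one and is supported at $s\in S$. It has maps
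$$a:Z\to M^{d-1},\qquad b:Z\to N,$$
given by $F'$ and by $(F,s)$. Let $N_i\subset N$ be the locus where $\dim F\otimes k(s)=i+1$. Over $N_i$ the fibres of $b$ are projective spaces of dimension $i$.

\begin{lemma}\label{lem:Z}
\begin{enumerate}[(1)]
\item For $i\ge1$ we have $\codim_NN_i\ge\frac{i(i+1)}2+2$.
\item $Z$ is a local complete intersection of pure dimension $\dim N$, and $b_*\cO_Z=\cO_N$.
\item For $\cF\in\QCoh(M^{d-1})$, and likewise in families, there is a natural isomorphism
$$H\big(j_*(\Theta\otimes\cF)\big)\cong(j\times\mathrm{id})_*\big(\Theta\otimes F_0\otimes b_*a^*\cF\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number of generators of $F$ at $s$ is at most the multiplicity $\mu$ of the spectral curve at $s$. The $\delta$-invariant of the curve is at least $\mu(\mu-1)/2$. By fact (c) of Subsection \ref{sub:moduli}, the image of $N_i$ in $B$ has codimension at least $i(i+1)/2$. On $N_i$ the sheaf $F$ is not invertible and the point $s$ is singular. Each of these two conditions lowers the dimension of the fibres over $B$ by at least one.

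(2) Write a point of $M^d\times S$ as $(E,\theta,x,\xi)$. Consider the $\mathbb P^{r-1}$-fibration over $M^d\times S$ of quotient lines $E_x\to\ell$. In it, $Z$ is the zero locus of the composite
$$E_x\otimes K_{X,x}^{-1}\xrightarrow{\ \theta-\xi\ }E_x\to\ell .$$
These are $r$ equations, so the expected dimension is $\dim M^d+1=\dim N$. By (1) we have $\dim Z\le\dim N$. Hence the Koszul complex, with terms $\bigwedge^t(E_x\otimes K_{X,x}^{-1})\otimes\ell^{-t}$, resolves $\cO_Z$.

Only the terms $t=0$ and $t=r$ have non-zero direct image on $M^d\times S$. So $b_*\cO_Z$ is the cone of a map from a line bundle to $\cO_{M^d\times S}$. As its support is $N$, it is the structure sheaf of a Cartier divisor, namely the scheme-theoretic image of $Z$. This image is $N$, because $b$ is surjective and $N$ is reduced.

(3) By \eqref{eq:limit} and base change, $H$ is given by the composite of the correspondences attached to $p$ and $q$, with a twist by $\omega_q$. This composite is the derived zero locus of a section of the rank $r$ bundle $\Omega_p$. Its underlying classical stack is the usual Hecke correspondence of Higgs bundles: $\theta$ preserves $E'$ and acts on $\ell=E/E'$ by $\xi$; cf.\ \cite[Section 5]{BB}. Here we choose the sign of the identification of $T^*\Bun^d$ with Higgs bundles so that the eigenvalue is $\xi$ and not $-\xi$. The correspondence preserves spectral curves. Over $B$ it has the expected dimension by (2), so it equals $Z$. Therefore
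$$H(j_*\cF)\cong(j\times\mathrm{id})_*b_*(\omega_q\otimes a^*\cF).$$
On $\Hk^d$ we have $\omega_q=\det E_x\otimes\ell^{-r}$, and
\begin{align*}
\det R\Gamma(E\otimes\vartheta)&=\det R\Gamma(E'\otimes\vartheta)\otimes\ell\otimes\vartheta_x,\\
\det R\Gamma(\det E\otimes\vartheta)&=\det R\Gamma(\det E'\otimes\vartheta)\otimes\det E_x\otimes\vartheta_x .
\end{align*}
Hence $\Theta_{E'}\otimes\omega_q\cong\Theta_E\otimes\vartheta_x^{r-1}$, and (3) follows from the projection formula.
\end{proof}

\begin{prop}\label{prop:hecke}
There are isomorphisms $\epsilon_1^d:H(\cP_1^{d-1})\xrightarrow{\sim}\cP_1^d\boxtimes\cE_1$.
\end{prop}

\begin{proof}
Let $\cG$ be the universal spectral sheaf on $\Sigma\times_B\cM$; it corresponds to $\cE_1$. Put $Y=N\times_B\cM$, and write $a,b$ also for their base changes to $\cM$. By Lemma \ref{lem:Z}(3), we must identify the two complexes
$$\cK_1=b_*a^*P^{d-1},\qquad\cK_2=P^d\boxtimes_\cM\cG^\flat$$
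on $Y$. Let $Y'\subset Y$ be the locus where $G$ is not invertible.

Outside $Y'$, formula \eqref{eq:P} applies. The sequence $0\to F'\to F\to\ell\to0$ gives an isomorphism $P_{F',G}\cong P_{F,G}\otimes G^\flat_s$, that is, $a^*P^{d-1}\cong b^*\cK_2$. Since $b_*\cO_Z=\cO_N$, we get $\cK_1\cong\cK_2$ on $Y\setminus Y'$.

We extend this isomorphism by Lemma \ref{lem:IC}. The extension is unique, so we may replace $\cM$ by a chart. Let $y\in Y'$ be a point of codimension $c$ in $Y$, lying over $N_i$. The map $Y\to N$ is flat, and $Y'$ has positive codimension in each fibre. Moreover $Y'$ lies over the locus of singular spectral curves. So $c\ge2$ if $i=0$. If $i\ge1$, Lemma \ref{lem:Z}(1) gives $c\ge i(i+1)/2+3$. In all cases
$$c\ge 2i+2 .$$

The sheaf $\cK_2$ is flat over $\cM$ with MCM fibres, hence MCM. So it lies in degree $0$, and $R\Gamma_y(\cK_2)\in D^{\ge c}$.

Since $P^{d-1}$ is flat over $M^{d-1}$, the complex $a^*P^{d-1}$ is a sheaf, flat over $Z$ with MCM fibres. By Lemma \ref{lem:Z}(2) it is MCM on $Z\times_B\cM$, which has pure dimension $\dim Y$. The fibre $b^{-1}(y)$ has dimension $i$, so $(\cK_1)_y\in D^{\le i}$. Every point of this fibre has codimension at least $c-i$, so $R\Gamma_y(\cK_1)\in D^{\ge c-i}\subset D^{\ge i+2}$. Thus Lemma \ref{lem:IC} applies.
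\end{proof}

\subsection{The Whittaker normalization}

For $\cF\in\bD(\Bun^0;R)$, put
$$W(\cF)=R\Hom_{\bD(\mathrm B\Gamma;R)}\big(\cO[m],\iota^+\cF\big).$$
This is an exact functor to complexes of $R$-modules. It commutes with restriction of scalars.

\begin{prop}\label{prop:whit}
There is a morphism $w_1:\cO[m]\to\iota^+\cP_1^0$ with the following property on every chart. If $\cF\in\bD(\Bun^0;R_n)$ reduces to $\cP_1^0$, then $W(\cF)$ is a free $R_n$-module of rank one in degree $0$. Moreover $w_1$ lifts to $W(\cF)$, and every lift is a basis.
\end{prop}

\begin{proof}
Let $V\subset H^0(X,\mathcal End\,E_0\otimes K_X)$ be the open set of Higgs fields with integral spectral curve. We first show that $V\cong\Gamma\times B$.

The entry of a Higgs field $\theta$ from the $i$-th summand of $E_0$ to the $i'$-th is a section of $K_X^{i-i'+1}$. It vanishes for $i'>i+1$ and is a constant for $i'=i+1$. On $V$ these constants are invertible, since $\theta$ has no proper non-zero invariant subbundle. So the summand $\vartheta^{r-1}$ generates the spectral sheaf and identifies it with $F_0$. This holds in families. Thus $V\to B$ is the $\Gamma$-torsor of isomorphisms $\pi_*F_0\cong E_0$ up to scalars, which is trivial. The map $V/\Gamma\to M^0$ is the Hitchin section $b\mapsto F_0$.

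Now let $n=1$. Put $\gamma=\mathrm{Lie}\,\Gamma$ and $\Lambda=\Sym(\gamma[1])$. Then $\bD(\mathrm B\Gamma;R_1)$ is the category of $\Gamma$-equivariant $\Lambda\otimes R_1$-modules. The tangent complex of $\Bun^0$ at $E_0$ has $H^{-1}=\gamma$. So the derived fibre $V^{\mathrm{der}}$ of $M^0\to\Bun^0$ over $E_0$ has classical truncation $V$, and the cohomology of its structure sheaf is $\Lambda\otimes\cO_V$.

By \eqref{eq:limit}, the complex $C=\iota^+\cP_1^0$ consists of the sections of $\Theta\otimes P^0$ on $V^{\mathrm{der}}\times_BU$. Here $U\to B$ is flat, and $P^0$ is a line bundle near the Hitchin section. Therefore $H^*(C)=\Lambda\otimes C_0$, where $C_0$ is the module of sections of an equivariant line bundle on $V\times_BU=\Gamma\times U$. In particular $C$ is a free $\Lambda$-module, and
$$R\Hom_\Lambda(k,C)=\det\gamma\otimes C_0[m].$$
Take derived $\Gamma$-invariants. We find that $W(\cP_1^0)$ is the module of sections over $U$ of a line bundle on $(V/\Gamma)\times_BM^0=M^0$, compatibly with change of chart. This line bundle is the product of the restrictions of $P^0$ and $\Theta$ and the line bundle attached to $\det\gamma$. The first factor is trivial by \eqref{eq:P}, since $F_0^\flat=\cO$. The other two come from characters of $\Gamma$, and they are trivial because the torsor $V\to B$ is trivial. We take for $w_1$ a global trivialization.

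For general $n$, apply $W$ to the triangles $\cF_1\to\cF_{i+1}\to\cF_i$. By induction each $W(\cF_i)$ lies in degree $0$, and we obtain short exact sequences. So $w_1$ lifts to $W(\cF)$. A lift gives a map $R_n\to W(\cF)$, which is an isomorphism by the five lemma.
\end{proof}

This completes the construction of $(\cP_1^d,\epsilon_1^d,w_1)$.

\section{Quasi-classical geometric Langlands correspondence}

The goal of this section is to prove Theorems \ref{theo:kernel} and \ref{theo:main}. In the first three subsections we keep the following conventions.
\begin{itemize}
\item $U=\Spec R_1$ is a chart, with lifts $R_n$ as in Subsection \ref{sub:moduli}, and $T=\Der_k(R_1)$.
\item All kernels and all universal objects are restricted to this chart.
\end{itemize}

\subsection{The action of the Hecke functor on extensions}

\begin{lemma}\label{lem:ext}
\begin{enumerate}[(1)]
\item The Kodaira--Spencer map induces an isomorphism of graded algebras $\bigwedge^*T\cong\Ext^*(\cP_1^d)$.
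\item $\Ext^{<0}(\cE_1)=0$, $\End(\cE_1)=R_1$, and the Kodaira--Spencer map $T\to\Ext^1(\cE_1)$ is an isomorphism.
\item Let $Y$ be a smooth variety and $\cQ$ a coherent sheaf on $T^*Y\times U$. Then
$$\Ext^*(\cP_1^d\boxtimes\cQ)\cong\textstyle\bigwedge^*T\otimes_{R_1}\Ext^*(\cQ)$$
as graded algebras.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functor $\Phi_1^d$ with parameters in $U$ is fully faithful. Under it, $\cP_1^d$ is the image of a line bundle of weight $d$ on the gerbe over the graph $U\subset M^0\times U$. The graph is a smooth affine closed subscheme, and the Kodaira--Spencer map identifies its normal bundle with $T$. The claim is now the Koszul computation of the self-extensions of a line bundle on a smooth subvariety.

(2) The family $\cE_1$ consists of simple sheaves on $S$, and $U$ is \'etale over their moduli space.

(3) Since $j_*$ is fully faithful, we may compute on $M^d\times T^*Y\times U$. The sheaves $\Theta\otimes P^d$ and $\cQ$ are perfect complexes on schemes smooth over $U$. So the K\"unneth formula applies. It has no Tor terms, because $\bigwedge^*T$ is projective.
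\end{proof}

We use these identifications from now on. The functor $H$ and the isomorphism $\epsilon_1^d$ give a homomorphism of graded $R_1$-algebras
$$\eta:\textstyle\bigwedge^*T=\Ext^*(\cP_1^{d-1})\longrightarrow\Ext^*(\cP_1^d\boxtimes\cE_1)=\bigwedge^*T\otimes\Ext^*(\cE_1).$$

\begin{prop}\label{prop:coproduct}
We have $\eta(v)=v\otimes1+1\otimes v$ for all $v\in T$. If $o\in\bigwedge^2T$ and $\eta(o)\in\bigwedge^2T\otimes1$, then $o=0$.
\end{prop}

\begin{proof}
By the first formula in \eqref{eq:ks}, $\eta(v)$ is the Kodaira--Spencer class of $\cP_1^d\boxtimes\cE_1$. The second formula computes this class and gives the first claim.

Since $\eta$ is multiplicative, the component of $\eta(v\wedge v')$ in $T\otimes\Ext^1(\cE_1)=T\otimes T$ is $v\otimes v'-v'\otimes v$. This map $\bigwedge^2T\to T\otimes T$ is injective, which gives the second claim.
\end{proof}

\subsection{Higgs bundles away from the diagonal}

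Let $X^{\circ}\subset X\times X$ be the complement of the diagonal. The next lemma depends on the assumption $g\ge2$.

\begin{lemma}\label{lem:diagonal}
Assume that all spectral curves over $U$ are smooth. Put $\cQ=(\cE_1\boxtimes\cE_1)|_{X^\circ}$.
\begin{enumerate}[(1)]
\item $\End(\cQ)=R_1$.
\item If $u\in\Ext^1(\cE_1)$ and $u\otimes1=1\otimes u$ in $\Ext^1(\cQ)$, then $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a closed point of $U$. Let $C$ be its spectral curve and $G$ the corresponding line bundle on $C$. Put $Y=C\times C$ and $D=C\times_XC$. The morphism
$$Y\to\mathrm{Jac}(X),\qquad(s,s')\mapsto\pi(s)-\pi(s'),$$
is generically finite, since $g\ge2$. Set-theoretically, $D$ is its fibre over $0$. The Stein factorization is a birational morphism $f:Y\to\overline Y$ onto a normal projective surface, and $D$ is the preimage of a finite set. Normality gives $H^0(Y\setminus D,\cO)=k$.

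By formal duality, $H^1_D(Y,\cO)$ is dual to the completion of $R^1f_*\omega_Y$ along $f(D)$. This is zero by the Grauert--Riemenschneider theorem. Hence
\begin{equation}\label{eq:inj}
H^1(Y,\cO)\to H^1(Y\setminus D,\cO)\quad\text{is injective.}
\end{equation}

(1) An endomorphism of $\cQ$ is a function on the family of the surfaces $Y\setminus D$, which is smooth and surjective over $U$. It is constant on each closed fibre, so it comes from $U$.

(2) The module $\Ext^1(\cE_1)=T$ is projective, with fibres $\Ext^1_S(G,G)$. So it suffices to treat each closed point. Let $N_C$ be the normal bundle of $C$ in $S$. There are exact sequences
\begin{gather*}
0\to H^1(C,\cO)\to\Ext_S^1(G,G)\to H^0(C,N_C),\\
0\to H^1(Y\setminus D,\cO)\to\Ext^1\big((G\boxtimes G)|_{X^\circ}\big)\to H^0(Y\setminus D,\mathrm{pr}_1^*N_C\oplus\mathrm{pr}_2^*N_C).
\end{gather*}
Let $\bar u$ be the image of $u$ in $H^0(C,N_C)$. The class $u\otimes1-1\otimes u$ maps to $(\mathrm{pr}_1^*\bar u,-\mathrm{pr}_2^*\bar u)$, so $\bar u=0$. Thus $u\in H^1(C,\cO)$. By \eqref{eq:inj}, we have $\mathrm{pr}_1^*u=\mathrm{pr}_2^*u$ in $H^1(Y,\cO)=H^1(C,\cO)^{\oplus2}$. Hence $u=0$.
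\end{proof}

\subsection{Local construction}

\begin{theo}\label{theo:local}
Let $(\cP_n^d,\epsilon_n^d,w_n)$ be a normalized eigen-kernel over $R_n$ which reduces to $(\cP_1^d,\epsilon_1^d,w_1)$. Then it lifts to $R_{n+1}$. Between any two lifts there is exactly one isomorphism reducing to the identity.
\end{theo}

\begin{proof}
We apply Lemma \ref{lem:lift}(3) to the functors $H$ and $(-)\boxtimes\cE_{n+1}$.

\medskip
\noindent\emph{Step 1: each $\cP_n^d$ lifts.} Put $o_d=o(\cP_n^d)\in\bigwedge^2T$. The obstruction to lifting $H(\cP_n^{d-1})$ is $\eta(o_{d-1})$. The obstruction to lifting $\cP_n^d\boxtimes\cE_n$ is $o_d\otimes1$. These two objects are identified by $\epsilon_n^d$, so
$$\eta(o_{d-1})=o_d\otimes1 .$$
By Proposition \ref{prop:coproduct}, $o_{d-1}=0$ for all $d$.

\medskip
\noindent\emph{Step 2: a preferred lift.} Choose lifts $\wt\cP^d$. Through $\epsilon_n^d$, both $H(\wt\cP^{d-1})$ and $\wt\cP^d\boxtimes\cE_{n+1}$ are lifts of $\cP_n^d\boxtimes\cE_n$. By Lemma \ref{lem:ext}, their difference can be written uniquely as
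$$e_d=[H(\wt\cP^{d-1})]-[\wt\cP^d\boxtimes\cE_{n+1}]=u_d\otimes1+1\otimes t_d,\qquad u_d,t_d\in T.$$
The isomorphism $\epsilon_n^d$ lifts if and only if $e_d=0$.

Suppose that each $\wt\cP^d$ is changed by some $v_d\in T$. By Proposition \ref{prop:coproduct}, $e_d$ changes by
\begin{equation}\label{eq:change}
\eta(v_{d-1})-v_d\otimes1=(v_{d-1}-v_d)\otimes1+1\otimes v_{d-1}.
\end{equation}
So there is exactly one choice of isomorphism classes of lifts for which all $t_d$ vanish. We make this choice, so that $e_d=u_d\otimes1$.

\medskip
\noindent\emph{Step 3: $u_d=0$.} This can be checked on a dense open subset of $U$. Since $U\to B$ is flat, we may assume that all spectral curves over $U$ are smooth.

Let $H^{(2)}$ be the restriction of $(H\boxtimes\mathrm{id}_X)\circ H$ to $\Bun^{d+1}\times X^\circ$. By base change, it is the pull-back and direct image along the stack of $(E''\subset E,x,x')$, where $x\ne x'$ and $E/E''$ has length two, with support $\{x,x'\}$. The involution $\sigma$ exchanging $x$ and $x'$ acts on this stack. Hence there is an isomorphism of $k[\lambda]$-linear functors
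\begin{equation}\label{eq:swap}
\sigma^+H^{(2)}\cong H^{(2)}.
\end{equation}

Put
$$\wt\cF=(\wt\cP^{d+1}\boxtimes\cE_{n+1}\boxtimes\cE_{n+1})|_{\Bun^{d+1}\times X^\circ},$$
and let $\cF$ be its reduction modulo $\lambda^n$. The isomorphisms $\epsilon_n^d$ and $\epsilon_n^{d+1}$ identify $H^{(2)}(\cP_n^{d-1})$ with $\cF$. So $\wt\cF'=H^{(2)}(\wt\cP^{d-1})$ is a second lift of $\cF$. Comparing both lifts with $H(\wt\cP^d)\boxtimes\cE_{n+1}$, we get
\begin{align*}
e:=[\wt\cF']-[\wt\cF]&=\eta(u_d)\otimes1+e_{d+1}\otimes1\\
&=(u_d+u_{d+1})\otimes1\otimes1+1\otimes u_d\otimes1 .
\end{align*}

There are two isomorphisms $\sigma^+\cF\to\cF$. The first, $\tau$, exchanges the two factors $\cE_n$; it lifts to $\wt\cF$. The second, $\tau'$, comes from \eqref{eq:swap}; it lifts to $\wt\cF'$. By Lemmas \ref{lem:ext}(3), \ref{lem:diagonal}(1) and \ref{lem:lift}(4), we have $\End(\cF)=R_n$. So $\tau$ and $\tau'$ differ by a unit of $R_n$. Units lift to $R_{n+1}$, and therefore $\tau$ lifts to $\wt\cF'$ as well.

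It follows that $e$ is invariant under the exchange of the last two factors, that is,
$$1\otimes u_d\otimes1=1\otimes1\otimes u_d .$$
Lemmas \ref{lem:ext}(3) and \ref{lem:diagonal}(2) now give $u_d=0$.

\medskip
\noindent\emph{Step 4: existence and uniqueness.} We have shown that all $e_d$ vanish, so all $\epsilon_n^d$ lift. The morphism $w_n$ lifts by Proposition \ref{prop:whit}. This proves existence.

Consider two lifts of the eigen-kernel. Both have $t_d=0$ for all $d$. By \eqref{eq:change}, there are isomorphisms $\phi_d$ between their $d$-th components which reduce to the identity. By Lemma \ref{lem:lift}(4), each $\phi_d$ is unique up to a factor in $1+\lambda^nR_{n+1}$. The same lemma and Proposition \ref{prop:whit} show that the $\phi_d$ respect the morphisms $\epsilon^d$ and $w$ up to factors in this group.

So there is exactly one $\phi_0$ which respects $w$. Compatibility with $\epsilon^d$ determines either of $\phi_{d-1}$ and $\phi_d$ uniquely from the other. Induction in both directions from $d=0$ gives exactly one isomorphism of eigen-kernels.
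\end{proof}

\subsection{Proof of Theorem \ref{theo:kernel}}

We use induction on $n$. Suppose that a lift of level $n$ is given. To an \'etale $M^0$-scheme we attach the $\infty$-groupoid of lifts to level $n+1$ of the restricted eigen-kernel. By flat descent, this is a sheaf on the \'etale site of $M^0$.

By Lemmas \ref{lem:ext} and \ref{lem:lift}(4) and Proposition \ref{prop:whit}, the objects and morphisms in Definition \ref{def:kernel} have no negative Ext groups. So this sheaf is a stack in ordinary groupoids. By Theorem \ref{theo:local}, its value on every chart is contractible. The charts cover $M^0$, and any affine scheme \'etale over a chart is again a chart. Hence the local lifts glue, and the global lift is unique up to a unique isomorphism. \qed

\subsection{Proof of Theorem \ref{theo:main}}

Let $(\cP_n^d,\epsilon_n^d,w_n)$ be the eigen-kernel of Theorem \ref{theo:kernel}. For $\cN$ of weight $d$, the object $\cP_n^d\otimes\cN$ has weight zero and descends to $L_n$. Define
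$$\Phi_n^d(\cN)=R\Gamma(L_n,\cP_n^d\otimes\cN)\in\bD(\Bun^d;A_n).$$
This is computed by a finite \v Cech complex. So $\Phi_n^d$ is continuous and $A_n$-linear, and its reduction modulo $\lambda^{n'}$ is $\Phi_{n'}^d$ for $n'\le n$. This gives property (1), and shows that the image lies in $\bD^{\el}(\Bun^d;A_n)$. The functor $H$ commutes with the \v Cech complex and with tensoring by $\cN$. So $\epsilon_n^d$ gives property (2).

Let $\rho^*$ be reduction modulo $\lambda$, and let $\rho_*$ be restriction of scalars along $A_n\to k$. Since $\Loc_n$ is flat over $A_n$, we have $\rho^*\Phi_n^d\cong\Phi_1^d\rho^*$ and $\Phi_n^d\rho_*\cong\rho_*\Phi_1^d$. On either side, an object $\cF$ has a finite filtration with graded pieces $\rho_*\rho^*\cF$, induced by the $\lambda$-adic filtration of $A_n$.

To prove full faithfulness, it is therefore enough to consider targets of the form $\rho_*\cN'$. For these,
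\begin{align*}
R\Hom(\cN,\rho_*\cN')&=R\Hom(\rho^*\cN,\cN')\\
&\cong R\Hom(\Phi_1^d\rho^*\cN,\Phi_1^d\cN')=R\Hom(\Phi_n^d\cN,\Phi_n^d\rho_*\cN'),
\end{align*}
because $\Phi_1^d$ is fully faithful.

The essential image of $\Phi_n^d$ is thus closed under extensions. Let $\cF\in\bD^{\el}(\Bun^d;A_n)$. By definition, $\rho^*\cF$ lies in the image of $\Phi_1^d$. So $\rho_*\rho^*\cF$ lies in the image of $\Phi_n^d$, and hence so does $\cF$. \qed

\section{Hecke eigensheaves}

We finish by deducing Corollary \ref{cor:eigen}. For a point $E\in\Loc_n(A_n)$, let $\cP_E^d$ be the pull-back of $\cP_n^d$ along $E$. Let $\delta_E^d$ be the weight $d$ part of the direct image of $A_n$ under $E:\Spec A_n\to\Loc_n$. The projection formula gives $\cP_E^d=\Phi_n^d(\delta_E^d)$.

\begin{proof}[Proof of Corollary \ref{cor:eigen}]
The pull-back of $\epsilon_n^d$ along $E$ is the required isomorphism $H(\cP_E^{d-1})\cong\cP_E^d\boxtimes E$.

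Every lift of $\cP_G^d$ lies in $\bD^{\el}(\Bun^d;A_n)$ by definition. By Theorem \ref{theo:main}, such lifts correspond to lifts $\cN$ of the skyscraper sheaf $\delta_G^d$ to $\QCoh(\Loc_n)_d$. Such an $\cN$ is a successive extension of $n$ copies of $\delta_G^d$. So it is a sheaf of length $n$ supported at $G$. It is flat over $A_n$, since its derived reduction is a sheaf.

The gerbe is trivial on every infinitesimal neighbourhood of $G$. Thus $\cN$ is a module over $\cO_{L_n,G}$ which is free of rank one over $A_n$. Up to isomorphism, this is the same as an $A_n$-algebra homomorphism $\cO_{L_n,G}\to A_n$. These homomorphisms are exactly the isomorphism classes of $\lambda$-connections $E$ lifting $G$, and then $\cN\cong\delta_E^d$.
\end{proof}

\end{document}
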